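\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{algorithm,algorithmic}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{problem}[definition]{Problem}

\newcommand{\bigo}{\mathcal{O}}
\newcommand{\tbigo}{\widetilde{\mathcal{O}}}
\newcommand{\BMM}{\mathrm{BMM}}
\newcommand{\Anc}{\mathsf{Anc}}
\newcommand{\Des}{\mathsf{Des}}
\newcommand{\Low}{\mathsf{Low}}
\newcommand{\lca}{\mathsf{lca}}
\newcommand{\rk}{\mathsf{rank}}
\newcommand{\rep}{\mathsf{rep}}
\newcommand{\loss}{\mathsf{loss}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
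\newcommand{\cU}{\mathcal{U}}

\title{\bf\LARGE All-Pairs LCA in DAGs:\\ Reaching Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the All-Pairs LCA problem we are given a directed acyclic graph (DAG) on $n$ vertices, and for every two vertices with a common ancestor we must report a \emph{lowest} one, that is, one with no other common ancestor among its descendants. The problem is at least as hard as Boolean matrix multiplication. The fastest known algorithm [Grandoni et al.~SODA'21] was published with running time $\tbigo(n^{2.447})$, and runs in time $\bigo(n^{2.367})$ with the latest bounds on rectangular matrix multiplication [Uzna\'nski~2026]. No progress on matrix multiplication can bring the exponent of that bound below $7/3$. Whether the matrix multiplication exponent $\omega$ can be reached has remained open.

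We show that it can. We give a deterministic reduction from All-Pairs LCA to Boolean matrix multiplication that loses only polylogarithmic factors, so the two problems are equivalent. The resulting running time is $n^{\omega+o(1)}$, which is at most $n^{9/4+o(1)}$ by the current bound on $\omega$. The main tool is a coloring of the ancestors of each vertex with polylogarithmically many colors, in which every monochromatic path stays inside one \emph{cluster} from a family shared by all vertices. Together with witness isolation, it confines the search for all $n^2$ answers to vertex sets of total size $\tbigo(n^2)$, which we then process cluster by cluster.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed acyclic graph (DAG) on $n$ vertices. A vertex $x$ is an \emph{ancestor} of $y$, and $y$ is a \emph{descendant} of $x$, if $G$ has a path from $x$ to $y$, possibly of length zero. A common ancestor of $u$ and $v$ is a \emph{lowest common ancestor} (LCA) if none of its other descendants is a common ancestor of $u$ and $v$. A pair may have no LCA, one, or many. The \emph{All-Pairs LCA problem} asks for one LCA of every pair that has one.

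Bender et al.~\cite{BFPSS05} solved the problem in time $\bigo(n^{(3+\omega)/2})$, where $\omega$ is the exponent of matrix multiplication. They also showed that it is at least as hard as transitive closure, and hence as Boolean matrix multiplication. Kowaluk and Lingas~\cite{KL05} and Czumaj et al.~\cite{CKL07} obtained faster algorithms by computing maximum witnesses of a Boolean product. The exponents of all these bounds are at least $2.5$.

Grandoni, Italiano, {\L}ukasiewicz, Parotsidis and Uzna\'nski~\cite{GILPU21} went below $2.5$ by splitting the DAG into chains and antichains. Their algorithm takes time $\tbigo(n^{1+2x})$, where $x$ solves $\omega(1,x,1)=3x$ and $\omega(1,x,1)$ is the exponent of multiplying an $n\times n^x$ matrix by an $n^x\times n$ matrix. At the time this gave $\tbigo(n^{2.447})$. Following the recent bound $\omega\le 9/4$~\cite{OpenAI26} (see also~\cite{ABZ26}), Uzna\'nski~\cite{Uzn26} improved the bounds on $\omega(1,x,1)$ and deduced that the same algorithm runs in time $n^{(3+\sqrt3)/2+o(1)}\le\bigo(n^{2.367})$. To our knowledge this is the best bound so far.

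Since $\omega(1,x,1)\ge2$, the exponent $1+2x$ is always at least $7/3$, which is now larger than $\omega$. Faster matrix multiplication therefore cannot close the gap between the upper and the lower bound. Whether All-Pairs LCA can be solved in matrix multiplication time is raised in~\cite{GILPU21} and listed as open by Mathialagan, Vassilevska Williams and Xu~\cite{MVX22}.

\paragraph{Our result.}
We settle this question up to polylogarithmic factors. If $n\times n$ Boolean matrices can be multiplied in time $\BMM(n)$, where $\BMM(n)/n^2$ is nondecreasing, then All-Pairs LCA can be solved in time $\tbigo(\BMM(n))$ (Theorem~\ref{thm:main}). The reduction is deterministic and uses Boolean matrix multiplication as a black box. In particular, All-Pairs LCA can be solved in time $n^{\omega+o(1)}\le n^{9/4+o(1)}$. Only the numerical value $9/4$ depends on the recent work on $\omega$.

The algorithm works as follows. For every vertex $u$ we color the ancestors of $u$ with polylogarithmically many colors, so that colors never increase along a path towards $u$. Every color has a \emph{level} $k$. An ancestor $x$ of level $k$ receives two labels. The first is a \emph{hub}, a vertex between $x$ and $u$ taken from a global set of size $\tbigo(n/2^k)$. The second is a \emph{cluster}, a set of fewer than $2^{k+1}$ ancestors of $u$ that contains $x$ and is taken from a global family. Neither label changes along a monochromatic path.

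For a pair $u,v$ we first find a common ancestor $w$ whose color for $u$ is smallest. All common ancestors that descend from $w$ then lie in one cluster $C$. Among them we find a vertex $y$ whose color for $v$ is smallest. All common ancestors that descend from $y$ are then ancestors of one hub $s$. It remains to find a lowest descendant of $y$ among the ancestors of $s$ in $C$, a task that no longer mentions $u$ or $v$.

The point is that many pairs share the same task. We choose $w$ by witness isolation, which has two effects. It lets us restrict a matrix product to the descendants of $w$, although $w$ depends on both $u$ and $v$. It also makes $u$ and $s$ determine $C$, up to polylogarithmically many options. Hence only $\tbigo(n^2/2^k)$ combinations $(C,s)$ occur at level $k$, and each concerns $\bigo(2^k)$ vertices. We can afford to solve all of them for every starting vertex $y$.

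\paragraph{Related work.}
In trees, LCA queries take constant time after linear preprocessing~\cite{HT84}. In DAGs, matrix multiplication time was known for graphs of small depth~\cite{CKL07}, for the pairs that have a unique LCA~\cite{KL07}, and for the pairs that have at most two~\cite{MVX22}. Bounds in terms of the transitive reduction were recently given in~\cite{HY26}. It matters that the algorithm may choose which LCA to return: checking a given table of candidate LCAs requires time $n^{2.5-o(1)}$ under a hyperclique hypothesis~\cite{MVX22}.

Several of our ingredients have earlier sources. Isolating witnesses of a Boolean product goes back to Seidel~\cite{Sei95} and Alon et al.~\cite{AGMN92}. Our deterministic version follows the plan of Alon and Naor~\cite{AN96}, with the polynomial set system of Kautz and Singleton~\cite{KS64}. The hub sets are built scale by scale, like Zwick's bridging sets~\cite{Zwi02}, and dispersers were used for related selection tasks by Indyk~\cite{Ind02}. Our labels are a substitute, computable by Boolean products, for Cohen's least-element labels of reachability sets~\cite{Coh97}. We do not use the chain-antichain decomposition of~\cite{GILPU21}.

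\section{Preliminaries}\label{sec:prelim}

We work on a word RAM with $\bigo(\log n)$-bit words and assume $n\ge2$. Logarithms are in base two, and $\tbigo(\cdot)$ hides factors polylogarithmic in $n$. We write $x\preceq y$ if $x$ is an ancestor of $y$, and set
\[
\Anc(y)=\{x: x\preceq y\},\qquad \Des(x)=\{y: x\preceq y\},\qquad [x,y]=\Des(x)\cap\Anc(y).
\]
We call $[x,y]$ an \emph{interval}. A vertex $z\in S$ is \emph{lowest in $S$} if $\Des(z)\cap S=\{z\}$. The set of common ancestors of $u$ and $v$ is $I(u,v)=\Anc(u)\cap\Anc(v)$.

\begin{problem}[All-Pairs LCA]
Given a DAG $G=(V,E)$, output for all $u,v\in V$ a vertex $\lca(u,v)$ that is lowest in $I(u,v)$, or report that $I(u,v)$ is empty.
\end{problem}

\paragraph{Matrix multiplication.}
Let $\BMM(m)\ge m^2$ bound the time of a deterministic algorithm for the Boolean product of two $m\times m$ matrices. We make the usual assumption that $\BMM(m)/m^2$ is nondecreasing, so that
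\begin{equation}\label{eq:regular}
\BMM(m)\le \frac{m^2}{n^2}\,\BMM(n)\qquad\text{for } m\le n.
\end{equation}
One may take $\BMM(m)=\bigo(m^{\omega+\varepsilon})$ for any fixed $\varepsilon>0$. We compute the relation $\preceq$ by $\bigo(\log n)$ squarings of the adjacency matrix with ones added on the diagonal. From then on we test $x\preceq y$ in constant time.

\paragraph{Isolating witnesses.}
Consider two lists $(P_i)$ and $(Q_j)$, each consisting of at most $m$ subsets of a ground set of size $m$. One $m\times m$ Boolean product tells which of the sets $P_i\cap Q_j$ are nonempty. We call the nonempty ones, indexed by the pairs $(i,j)$, an \emph{intersection family of order $m$}. Such a family is always given by the two lists. A set $F$ \emph{isolates} a set $S$ if $|S\cap F|=1$. The next lemma is proved in Section~\ref{sec:missing}.

\begin{lemma}\label{lem:isolation}
Given an intersection family $\cS$ of order $m\le n$, we can deterministically compute in time $\tbigo(\BMM(m))$ a list of $t=\bigo(\log^4 n)$ sets $F_1,\dots,F_t$ such that every $S\in\cS$ is isolated by some $F_i$. Within the same time we obtain, for all $S\in\cS$ and all $i$, the number $\min\{2,|S\cap F_i|\}$ and, when it equals $1$, the element of $S\cap F_i$.
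\end{lemma}

In particular, the lemma finds an element, or \emph{witness}, of every $S\in\cS$.

\paragraph{Dispersers.}
We use the following explicit construction, stated here with error parameter $1/2$.

\begin{theorem}[Ta-Shma, Umans and Zuckerman~\cite{TUZ07}]\label{thm:disperser}
For all powers of two $2\le K\le N$ there is a bipartite graph with $N$ left vertices, left degree $\Delta\le(\log N)^{\bigo(1)}$, and $J=\Omega(K\Delta/\log^3N)$ right vertices, in which every set of at least $K$ left vertices has at least $J/2$ neighbors. The neighbors of a left vertex can be computed deterministically in time $(\log N)^{\bigo(1)}$.
\end{theorem}

It serves only to make Lemma~\ref{lem:hubs} deterministic.

\section{Fast Hub-Cluster Decomposition}\label{sec:decomposition}

Let $L=\lfloor\log n\rfloor$. A \emph{color} is a triple of integers, and colors are compared lexicographically. The first coordinate of a color is its \emph{level}. In this section we prove the following theorem.

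\begin{theorem}\label{thm:decomposition}
In deterministic time $\tbigo(\BMM(n))$ we can compute sets $H_0,\dots,H_L\subseteq V$ of \emph{hubs}, indexed families $\cC_0,\dots,\cC_L$ of nonempty vertex sets called \emph{clusters}, and, for every pair $x\preceq u$, a color $\chi_u(x)$, a hub $h_u(x)$ and a pointer to a cluster $C_u(x)$, with the following properties.
\begin{enumerate}[(a)]\itemsep0pt
\item All colors come from a fixed set of $\tbigo(1)$ triples, with levels in $\{0,\dots,L\}$.
\item For every $k$ we have $|H_k|=\tbigo(n/2^k)$ and $\sum_{C\in\cC_k}|C|\le n|H_k|$, and every $C\in\cC_k$ has $|C|<2^{k+1}$.
\item If $\chi_u(x)$ has level $k$, then $h_u(x)\in H_k\cap[x,u]$, $C_u(x)\in\cC_k$, and $x\in C_u(x)\subseteq\Anc(u)$.
\item If $x\preceq x'\preceq u$, then $\chi_u(x')\le\chi_u(x)$. If moreover $\chi_u(x')=\chi_u(x)$, then $h_u(x')=h_u(x)$ and $C_u(x')=C_u(x)$.
\end{enumerate}
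\end{theorem}

We begin with the hubs. Each set of hubs has to hit the large intervals that end at a hub of the previous level.

\begin{lemma}\label{lem:hubs}
In deterministic time $\tbigo(\BMM(n))$ we can compute sets $H_0=V,H_1,\dots,H_L$ with $|H_k|=\bigo(n\log^4n/2^k)$ such that, with $H_{L+1}=\emptyset$, the following holds for $0\le k\le L$:
\begin{equation}\label{eq:hubs}
\text{if } r\in H_k \text{ and } [x,r]\cap H_{k+1}=\emptyset,\text{ then } |[x,r]|<2^{k+1}.
\end{equation}
\end{lemma}

\begin{proof}
For $k=L$, condition \eqref{eq:hubs} holds because $n<2^{L+1}$. Let $k<L$ and suppose that $H_k$ is known. Apply Theorem~\ref{thm:disperser} with $K=2^{k+1}$ and with $N$ the least power of two that is at least $n$, and identify $V$ with $n$ of the left vertices. The neighbors in $V$ of a right vertex form a \emph{bucket}. A set of $K$ left vertices has at most $K\Delta$ neighbors, so $J\le2K\Delta$. The buckets have total size at most $n\Delta$. We discard those of size greater than $4n\Delta/J$, of which there are at most $J/4$. Each remaining bucket has size $\bigo(n\log^3n/K)$, and every subset of $V$ with at least $K$ vertices meets at least $J/4$ remaining buckets.

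For all $x\in V$, all $r\in H_k$ and all remaining buckets $B$, we test whether $\Des(x)$ meets $\Anc(r)\cap B$, that is, whether $[x,r]$ meets $B$. There are at most $|H_k|\cdot J=\tbigo(n)$ pairs $(r,B)$, so $\tbigo(1)$ Boolean products of order $n$ suffice.

Call a pair $(x,r)$ \emph{large} if $[x,r]$ meets at least $J/4$ remaining buckets. This includes all pairs with $|[x,r]|\ge K$. For any collection of large pairs, some remaining bucket meets the intervals of at least a quarter of them, by averaging. We find such a bucket in time $\tbigo(n^2)$ from the test results, remove the pairs it serves, and repeat. After $\bigo(\log n)$ rounds no large pair is left. The union $H_{k+1}$ of the chosen buckets has size $\bigo(n\log^4n/K)$ and satisfies \eqref{eq:hubs}.
\end{proof}

If randomness is allowed, it is enough to put each vertex into $H_k$ independently with probability $\min\{1,c\log n/2^k\}$, for a large constant $c$. The conclusion of the lemma then holds with high probability.

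Next we choose an element from each set of an intersection family, in such a way that the choice changes only $\tbigo(1)$ times along any nested sequence of sets.

\begin{lemma}\label{lem:representatives}
Given an intersection family $\cS$ of order $n$, we can deterministically compute in time $\tbigo(\BMM(n))$, for every $S\in\cS$, an element $\rep(S)\in S$ and a nonnegative integer $\rk(S)=\bigo(\log^4n)$ with the following property. If $S,S'\in\cS$ and $S'\subseteq S$, then $\rk(S')\le\rk(S)$, and equality implies $\rep(S')=\rep(S)$.
\end{lemma}

\begin{proof}
Take $F_1,\dots,F_t$ from Lemma~\ref{lem:isolation} and set
\[
\rk(S)=\sum_{i=1}^t\min\{2,|S\cap F_i|\}.
\]
Let $\rep(S)$ be the element of $S\cap F_i$ for the first $F_i$ that isolates $S$. If $S'\subseteq S$, each term of $\rk(S')$ is at most the corresponding term of $\rk(S)$. If the ranks are equal, then all the terms are equal. In that case the first set $F_i$ that isolates $S$ is also the first that isolates $S'$, and the singletons $S'\cap F_i\subseteq S\cap F_i$ coincide.
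\end{proof}

We use this lemma twice: on descendants to choose hubs, and on ancestors to form clusters.

\begin{proof}[Proof of Theorem~\ref{thm:decomposition}]
Compute $H_0,\dots,H_L$ by Lemma~\ref{lem:hubs}.

\smallskip\noindent\emph{Choosing hubs.}
For each $k$, apply Lemma~\ref{lem:representatives} to the nonempty sets
\[
H_k\cap[x,u]=(H_k\cap\Des(x))\cap\Anc(u),\qquad x,u\in V,
\]
and call the resulting functions $\rk_k$ and $\rep_k$. For $x\preceq u$, let $k_u(x)$ be the largest $k$ with $H_k\cap[x,u]\ne\emptyset$. It exists because $H_0=V$. With $k=k_u(x)$, we set $h_u(x)=\rep_k(H_k\cap[x,u])$.

\smallskip\noindent\emph{Forming clusters.}
For each $k$ and each $r\in H_k$, let
\[
X_{k,r}=\{x\in\Anc(r): [x,r]\cap H_{k+1}=\emptyset\}.
\]
These sets take one Boolean product per level. For each $k$, apply Lemma~\ref{lem:representatives} to the nonempty sets $\Anc(x)\cap X_{k,r}$, where $x\in V$ and $r\in H_k$, and call the resulting functions $\rk'_k$ and $\rep'_k$. If $x\in X_{k,r}$, then $\Anc(x)\cap X_{k,r}$ contains $x$ and so is nonempty. We can therefore partition $X_{k,r}$ into the sets
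\[
C_{k,r,b}=\{x\in X_{k,r}: \rep'_k(\Anc(x)\cap X_{k,r})=b\},\qquad b\in X_{k,r}.
\]
The family $\cC_k$ consists of the nonempty sets $C_{k,r,b}$, indexed by $(k,r,b)$.

\smallskip\noindent\emph{Assigning colors.}
Let $x\preceq u$, $k=k_u(x)$ and $r=h_u(x)$. Then $x\preceq r$, and $[x,r]\subseteq[x,u]$ misses $H_{k+1}$ by the maximality of $k$. Hence $x\in X_{k,r}$. We let $C_u(x)$ be the part of $X_{k,r}$ that contains $x$, and we set
\[
\chi_u(x)=\bigl(\,k,\ \ \rk_k(H_k\cap[x,u]),\ \ -\rk'_k(\Anc(x)\cap X_{k,r})\,\bigr).
\]
Apart from Lemma~\ref{lem:hubs}, the construction uses $\bigo(\log n)$ products and calls to Lemma~\ref{lem:representatives}, and $\tbigo(n^2)$ further time.

\smallskip\noindent\emph{Checking the properties.}
Property (a) follows from the bound on the ranks. For (b), the clusters that belong to one hub $r\in H_k$ are disjoint, so the clusters of $\cC_k$ have total size at most $n|H_k|$. Every $x\in C_{k,r,b}$ satisfies $b\preceq x\preceq r$, so $C_{k,r,b}\subseteq[b,r]$. Since $b\in X_{k,r}$, condition \eqref{eq:hubs} gives $|[b,r]|<2^{k+1}$. Property (c) holds by construction, as $C_u(x)\subseteq\Anc(r)\subseteq\Anc(u)$.

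For (d), let $x\preceq x'\preceq u$ and compare the two colors one coordinate at a time. We have $[x',u]\subseteq[x,u]$, so $k_u(x')\le k_u(x)$. Suppose that both levels equal $k$. Then $H_k\cap[x',u]\subseteq H_k\cap[x,u]$, so the second coordinate of $\chi_u(x')$ is at most that of $\chi_u(x)$. Suppose that these are equal too. By Lemma~\ref{lem:representatives}, $x$ and $x'$ have the same hub $r$, and so both lie in $X_{k,r}$. Now $\Anc(x)\cap X_{k,r}\subseteq\Anc(x')\cap X_{k,r}$. Because of the minus sign, the third coordinate of $\chi_u(x')$ is at most that of $\chi_u(x)$. If these are also equal, the two sets have the same representative, and $x$ and $x'$ lie in the same part of $X_{k,r}$.
\end{proof}

\section{All-Pairs LCA in DAGs}\label{sec:lca}

Fix a decomposition as in Theorem~\ref{thm:decomposition}. We will replace each pair of vertices by a question about a single cluster.

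\begin{definition}
A \emph{local query} is a triple $(C,s,y)$, where $C$ is a cluster, $s\in V$ and $y\in C\cap\Anc(s)$. An \emph{answer} to it is a descendant of $y$ that is lowest in $C\cap\Anc(s)$. The pair $(C,s)$ is the \emph{type} of the query.
\end{definition}

Every local query has an answer. In Section~\ref{sec:reduce} we reduce All-Pairs LCA to local queries of few types, in Section~\ref{sec:answer} we answer them, and in Section~\ref{sec:together} we derive the main theorem.

\subsection{Reducing to Local Queries}\label{sec:reduce}

For a vertex $u$ and a color $c$, let $Z_{u,c}=\{x\in\Anc(u):\chi_u(x)=c\}$. If $I(u,v)\neq\emptyset$, let
\[
c(u,v)=\min\{\chi_u(x):x\in I(u,v)\}.
\]
This quantity is not symmetric in $u$ and $v$. The problem is symmetric, so it suffices to handle the ordered pairs with $I(u,v)\ne\emptyset$ and $c(u,v)\le c(v,u)$. We call these pairs \emph{oriented}. Algorithm~\ref{alg:queries} produces one local query for each of them.

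\begin{algorithm}[t]
\caption{Compute a local query for every oriented pair.}\label{alg:queries}
\textbf{Input:} The relation $\preceq$ and the decomposition of Theorem~\ref{thm:decomposition}.\\
\textbf{Output:} A local query $(C,s,y)$ for every oriented pair $(u,v)$.
\begin{algorithmic}[1]
\FOR{each color $c$}
  \STATE Apply Lemma~\ref{lem:isolation} to the nonempty sets $Z_{u,c}\cap\Anc(v)$, $u,v\in V$; call the list $\cF_c$ \label{ln:isolate}
  \FOR{each $F\in\cF_c$}
    \STATE For all $u$, compute $N_{u,c,F}=\{x\in\Anc(u): \Anc(x)\cap Z_{u,c}\cap F\neq\emptyset\}$ \label{ln:mask}
    \FOR{each color $c'$}
      \STATE Find a witness of every nonempty set $N_{u,c,F}\cap Z_{v,c'}$, $u,v\in V$ \label{ln:witness}
    \ENDFOR
  \ENDFOR
\ENDFOR
\FOR{each oriented pair $(u,v)$}
  \STATE $c\gets c(u,v)$
  \STATE Let $F\in\cF_c$ isolate $Z_{u,c}\cap\Anc(v)$, and let $w$ be the isolated vertex
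  \STATE Let $c'$ be the smallest color with $N_{u,c,F}\cap Z_{v,c'}\ne\emptyset$, and let $y$ be the witness of this set \label{ln:y}
  \STATE Output $(C,s,y)$, where $C=C_u(w)$ and $s=h_v(y)$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:queries}
Algorithm~\ref{alg:queries} runs in time $\tbigo(\BMM(n))$. For every oriented pair $(u,v)$ it outputs a local query, and every answer to that query is an LCA of $u$ and $v$.
\end{lemma}

\begin{proof}
There are $\tbigo(1)$ colors, and each list $\cF_c$ has $\tbigo(1)$ sets. Lines~\ref{ln:isolate} and~\ref{ln:witness} are calls to Lemma~\ref{lem:isolation}, and line~\ref{ln:mask} takes one Boolean product. Each of these lines is executed $\tbigo(1)$ times. Line~\ref{ln:isolate} also tells which sets $Z_{u,c}\cap\Anc(v)$ are nonempty, and this gives all values $c(u,v)$. The last loop takes $\tbigo(1)$ lookups per pair. This proves the time bound.

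Fix an oriented pair $(u,v)$, write $I=I(u,v)$, and let $c,F,w$ be as in the algorithm, so that
\begin{equation}\label{eq:isolated}
Z_{u,c}\cap F\cap\Anc(v)=\{w\}.
\end{equation}
We first claim that
\begin{equation}\label{eq:mask}
N_{u,c,F}\cap\Anc(v)=I\cap\Des(w).
\end{equation}
The right side is contained in the left side because $w\in Z_{u,c}\cap F$. Conversely, let $x$ belong to the left side. Then $x\in I$, and $x$ has an ancestor $w'\in Z_{u,c}\cap F$. Since $w'\preceq x\preceq v$, equation \eqref{eq:isolated} forces $w'=w$. This proves \eqref{eq:mask}.

The set in \eqref{eq:mask} contains $w$. So line~\ref{ln:y} is well defined, and $y$ minimizes $\chi_v$ over $I\cap\Des(w)$. We next claim that
\begin{equation}\label{eq:local}
I\cap\Des(y)=C\cap\Anc(s)\cap\Des(y).
\end{equation}
The right side is contained in the left side, since $C\subseteq\Anc(u)$ and $s\preceq v$ by Theorem~\ref{thm:decomposition}(c). Conversely, let $x\in I\cap\Des(y)$, so that $w\preceq y\preceq x$. We use parts (c) and (d) of Theorem~\ref{thm:decomposition} once for $u$ and once for $v$.
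\begin{itemize}\itemsep0pt
\item We have $\chi_u(x)\le\chi_u(w)=c$, and $c$ is the minimum of $\chi_u$ on $I$. Thus $\chi_u(x)=\chi_u(w)$, and $x\in C_u(x)=C_u(w)=C$.
\item We have $\chi_v(x)\le\chi_v(y)$, and $y$ minimizes $\chi_v$ over $I\cap\Des(w)$, which contains $x$. Thus $\chi_v(x)=\chi_v(y)$, and $x\preceq h_v(x)=h_v(y)=s$.
\end{itemize}
This proves \eqref{eq:local}. In particular $y\in C\cap\Anc(s)$, so $(C,s,y)$ is a local query.

Let $z$ be an answer to it. By \eqref{eq:local}, $z\in I$. Any descendant $z'\in I$ of $z$ is also a descendant of $y$, so it lies in $C\cap\Anc(s)$, again by \eqref{eq:local}. Since $z$ is lowest in that set, $z'=z$. Hence $z$ is lowest in $I$.
\end{proof}

There can be about $n^2$ queries, so we cannot afford to scan a cluster for each of them. The next lemma shows that large clusters occur in correspondingly few types.

\begin{lemma}\label{lem:types}
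For every $k$, the queries output by Algorithm~\ref{alg:queries} have $\tbigo(n^2/2^k)$ distinct types $(C,s)$ with $C\in\cC_k$.
\end{lemma}

\begin{proof}
Consider an oriented pair $(u,v)$ with associated $c,F,w,y,C,s$, where $c$ has level $k$. These are exactly the pairs whose cluster $C=C_u(w)$ is taken from $\cC_k$. As $y\in I(u,v)$ and the pair is oriented,
\[
\chi_v(y)\ge c(v,u)\ge c(u,v)=c.
\]
So $\chi_v(y)$ has level at least $k$, and $s$ belongs to $H_k\cup\dots\cup H_L$, a set of size $\tbigo(n/2^k)$.

Moreover $w\preceq y\preceq s\preceq v$. Hence $w\in\Anc(s)\subseteq\Anc(v)$, and \eqref{eq:isolated} implies
\[
Z_{u,c}\cap F\cap\Anc(s)=\{w\}.
\]
The left side does not involve $v$. Thus the tuple $(u,c,F,s)$ determines $w$, and with it the type $(C_u(w),s)$. There are $n$ choices of $u$, $\tbigo(1)$ choices of $(c,F)$, and $\tbigo(n/2^k)$ choices of $s$.
\end{proof}

\subsection{Answering Local Queries}\label{sec:answer}

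For every type $(C,s)$ that occurs, we tabulate an answer for all starting vertices $y\in C\cap\Anc(s)$. Types with the same cluster are handled together.

\begin{lemma}\label{lem:answers}
All local queries output by Algorithm~\ref{alg:queries} can be answered deterministically in total time $\tbigo(\BMM(n))$.
\end{lemma}

\begin{proof}
We sort the queries by type in time $\tbigo(n^2)$. For a cluster $C$, let $T_C$ be the set of vertices $s$ such that the type $(C,s)$ occurs. We split $T_C$ into $\lceil|T_C|/|C|\rceil$ batches of at most $|C|$ vertices, and we process each batch in two steps over the ground set $C$.

First, for all $s$ in the batch and all $x\in C$, we test whether $C\cap\Anc(s)$ meets $(C\cap\Des(x))\setminus\{x\}$. This is one Boolean product of order $|C|$. It yields the set $\Low(C,s)$ of lowest vertices of $C\cap\Anc(s)$: these are the $x\in C\cap\Anc(s)$ for which the intersection is empty.

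Second, we use Lemma~\ref{lem:isolation} to find a witness of every nonempty set $\Low(C,s)\cap\Des(y)$, for $s$ in the batch and $y\in C$. When $y\in C\cap\Anc(s)$ this set is nonempty, and its witness answers $(C,s,y)$.

The matrices of a batch are filled in time $\bigo(|C|^2)$, so a batch costs $\tbigo(\BMM(|C|))$. By \eqref{eq:regular}, the total time is at most $\tbigo(\BMM(n)/n^2)$ times
\[
\sum_{k=0}^L\sum_{C\in\cC_k}\Bigl(\frac{|T_C|}{|C|}+1\Bigr)|C|^2
\;\le\;\sum_{k=0}^L2^{k+1}\Bigl(\sum_{C\in\cC_k}|T_C|+\sum_{C\in\cC_k}|C|\Bigr),
\]
where we used $|C|<2^{k+1}$. The first inner sum on the right is $\tbigo(n^2/2^k)$ by Lemma~\ref{lem:types}, and so is the second by Theorem~\ref{thm:decomposition}(b). The whole expression is therefore $\tbigo(n^2)$.
\end{proof}

\subsection{Putting the Pieces Together}\label{sec:together}

\begin{theorem}[Main Theorem]\label{thm:main}
All-Pairs LCA in an $n$-vertex DAG can be solved deterministically in time $\tbigo(\BMM(n))$. In particular, it can be solved in time $\bigo(n^{\omega+\varepsilon})$ for every $\varepsilon>0$.

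Conversely, if All-Pairs LCA can be solved in time $T(n)$, then two $n\times n$ Boolean matrices can be multiplied in time $T(3n)+\bigo(n^2)$.
\end{theorem}

\begin{proof}
We compute $\preceq$, build the decomposition of Theorem~\ref{thm:decomposition}, run Algorithm~\ref{alg:queries}, and answer its queries by Lemma~\ref{lem:answers}. Each step takes deterministic time $\tbigo(\BMM(n))$. The pairs without a common ancestor are detected in line~\ref{ln:isolate} of Algorithm~\ref{alg:queries}. For any other $u,v$, at least one of $(u,v)$ and $(v,u)$ is oriented, and by Lemma~\ref{lem:queries} the answer to its query is an LCA of $u$ and $v$.

The converse is the known lower bound (cf.~\cite{BFPSS05}), which we recall. Given Boolean matrices $P$ and $Q$, create vertices $u_i,z_i,v_i$ for $1\le i\le n$. Add the edge $(z_\ell,u_i)$ whenever $P[i,\ell]=1$, and the edge $(z_\ell,v_j)$ whenever $Q[\ell,j]=1$. Then $u_i$ and $v_j$ have an LCA if and only if entry $(i,j)$ of the product is $1$.
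\end{proof}

With $\omega\le9/4$~\cite{OpenAI26}, the running time is $\bigo(n^{9/4+\varepsilon})$ for every $\varepsilon>0$.

\section{Missing Proof from Section~\ref{sec:prelim}}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:isolation}]
The case $m=1$ is trivial. Let $m\ge2$, let $\lambda=\lceil\log m\rceil$, and identify the ground set with $\{0,\dots,m-1\}$, each element written with $\lambda$ bits.

\smallskip\noindent\emph{Probing a set.}
Fix a set $F$. For each bit position $b$ and each $e\in\{0,1\}$, one Boolean product tells, for all $S\in\cS$, whether $S\cap F$ has an element whose $b$-th bit is $e$. The set $S\cap F$ is empty exactly when all these tests fail. It has at least two elements exactly when both tests succeed at some position. In the remaining case the tests spell out its only element. We call this \emph{probing} $F$. It takes $2\lambda$ products, and it gives the second part of the lemma once $F_1,\dots,F_t$ are known.

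\smallskip\noindent\emph{Blocks.}
Choose a prime $p$ with $8\lambda^2\le p\le16\lambda^2$. For an element $z$, let $f_z$ be the polynomial over $\mathbb{F}_p$ of degree less than $\lambda$ whose coefficients are the bits of $z$. Define $p^2$ \emph{blocks}
\[
B_{a,b}=\{z:f_z(a)=b\},\qquad a,b\in\mathbb{F}_p.
\]
Every element lies in exactly $p$ blocks. Two distinct elements lie together in fewer than $\lambda$ blocks, because their polynomials are distinct.

\smallskip\noindent\emph{One pass.}
We build the list in passes. Let $\cU\subseteq\cS$ consist of the members that are not yet isolated when the pass begins. We start with $F$ equal to the whole ground set. While $F\neq\emptyset$, we append a copy of $F$ to the list and then delete from $F$ the elements of one block, chosen as follows.

For a block $B$, let $\loss(B)$ be the number of $S\in\cU$ with $|S\cap F|\ge2$ and $S\cap F\subseteq B$. We compute these numbers by probing $F$ and all the sets $F\setminus B$. Each $S$ is counted by fewer than $\lambda$ blocks, so $\sum_B\loss(B)\le\lambda|\cU|$. Call $B$ \emph{heavy} if $|B\cap F|\ge|F|/(2p)$. We have $\sum_B|B\cap F|=p|F|$, and the blocks that are not heavy contribute at most half of this sum. Hence some heavy block satisfies
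\begin{equation}\label{eq:loss}
\loss(B)\le\frac{2\lambda|\cU|}{p}\cdot\frac{|B\cap F|}{|F|},
\end{equation}
and we delete such a block. Every step removes at least a $1/(2p)$ fraction of $F$, so the pass has $\bigo(p\log m)=\bigo(\lambda^3)$ steps.

\smallskip\noindent\emph{Progress.}
For $S\in\cU$, the number $|S\cap F|$ is positive at the start of the pass and zero at its end. If it ever equals $1$, then $S$ is isolated by a set on the list. Otherwise it drops from at least $2$ to $0$ in one step, and $S$ is counted in the loss of the block deleted in that step. Summed over the steps of the pass, the fractions $|B\cap F|/|F|$ amount to at most $\sum_{i=1}^m1/i\le1+\ln m\le2\lambda$. By \eqref{eq:loss}, at most $4\lambda^2|\cU|/p\le|\cU|/2$ members of $\cU$ remain unisolated after the pass.

Since $|\cS|\le m^2$, we are done after $\bigo(\lambda)$ passes. The list has $\bigo(\lambda^4)$ sets, and each step makes $\bigo(p^2)$ probes. The total time is $\tbigo(\BMM(m))$.
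\end{proof}

\section{Conclusions and Open Problems}

Up to polylogarithmic factors, finding an LCA for every pair of vertices in a DAG costs the same as deciding which pairs have a common ancestor. We made no attempt to optimize these factors, and in the deterministic reduction they are large. It would be interesting to know whether time $\bigo(\BMM(n))$ is possible.

Our algorithm does not control which LCA it returns, so it gives no new bound for maximum witnesses of Boolean products. For the same reason it does not directly list several LCAs per pair. Listing two or three is possible within the known bound for maximum witnesses, while listing four requires time $n^{2.5-o(1)}$ under a hyperclique hypothesis~\cite{MVX22}. We leave open whether two or three LCAs per pair can be listed in matrix multiplication time.

\end{document}
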